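\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\tm}{\widetilde\mu}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{Mass and Charge Renormalization to All Orders\\ in Non-Perturbative Relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study quantum electrodynamics in four space-time dimensions, with pair creation and a massless photon, on a lattice of spacing $1/\Lambda$. We prove that, after mass and charge are renormalized, its Schwinger functions agree with the renormalized Feynman series of the continuum theory up to an error $O(\alpha^n+\Lambda^{-1/2})$, for every $n$ and all $\Lambda\le\exp(\alpha^{-\delta})$. The series is therefore the asymptotic expansion of a well-defined theory, and the effect of the cut-off can be pushed beyond all orders in $\alpha$. The result holds in infinite volume for the electromagnetic field, and on a fixed torus for functions involving electron fields.
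\end{abstract}

\section{Introduction}

The predictions of quantum electrodynamics (QED) are terms of a formal power series in the fine structure constant $\alpha$. Since Dyson \cite{Dy} it has been understood that each term is finite once mass and charge are renormalized. It is a different question whether some well-defined theory has this series as its expansion.

Hainzl and Seiringer \cite{HS} took up this question for the Pauli-Fierz model of a non-relativistic electron. They computed the binding energy to first order in $\alpha$ at fixed ultraviolet cut-off $\Lambda$, and showed that the result has a limit as $\Lambda\to\infty$ after mass renormalization. They left open the control of the error terms for large $\Lambda$, and with it the removal of the cut-off beyond leading order. For the spinless version of that model, Futakuchi \cite{Fu} has recently shown that mass renormalization at fixed $\alpha$ is impossible, as Lieb and Loss \cite{LL} had expected.

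The same question is open for the relativistic theory, as is noted for instance in \cite{ZV}. Order-by-order renormalizability is proved in \cite{FHRW,KK}; for lattice regularizations see \cite{Sh,Re,Gi}. The non-perturbative results we know of in four dimensions concern an electron \cite{DH} or a photon \cite{Ma} whose mass is tied to the cut-off. The ultraviolet problem has been treated in two and three dimensions \cite{FMR,Di}, where the theory is super-renormalizable. For the scalar $\varphi^4_4$ model, control over arbitrarily many scales goes back to \cite{GK}.

Our goal is to answer the question for relativistic QED, to all orders. The obstacle is the one met in \cite{HS}. Direct estimates bound the remainder after $n$ terms by $(\alpha\Lambda^C)^n$, while the individual terms differ from their continuum values by inverse powers of $\Lambda$. No choice of $\Lambda$ makes both errors small to high order. We show that the power $\Lambda^C$ can be replaced by a power of $\log\Lambda$.

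We use the standard non-compact lattice theory with staggered electrons. Its parameters are the bare charge, the bare mass and the cut-off, and we add no other interaction. We find bare parameters, depending on $\alpha$ and $\Lambda$, for which
\[
\big|\,\text{Schwinger function}-\text{renormalized continuum series up to order }\alpha^{n-1}\big|\le C_n\big(\alpha^n+\Lambda^{-1/2}\big)
\]
whenever $\Lambda\le\exp(\alpha^{-\delta})$. Here $\delta>0$ is a universal constant, which we have not optimized. The precise statement is Theorem~\ref{main} in Section~\ref{ren}. We do not take $\Lambda\to\infty$ at fixed $\alpha$, a limit that is expected to be a free theory.

The proof uses no cluster expansion. We write the effective action of the electrons as an integral over scales of the local density of states of the Dirac operator. The integrand is positive, and deleting it wherever it is large leaves a log-concave measure that dominates the true one. In this measure the electron propagator concentrates around its mean. The mean, where a linear divergence could occur, is fixed by two Ward identities.

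Several ingredients are borrowed. Induction over scales by concentration and a self-consistent equation is the strategy of local laws for random matrices \cite{EY}, applied to the Anderson model in \cite{BDH}. Convexity and Langevin dynamics are used for massless fields in \cite{NS,FS}. Bounds on propagators that are uniform in the gauge field appear in \cite{VW}, and the idea of differentiating the propagator to lower its divergence is Ward's \cite{Wa}. The perturbative part of Section~\ref{ren} follows the method of \cite{Po,KK}.

Section~\ref{set} defines the model. Section~\ref{act} constructs the log-concave measure, and Section~\ref{prop} shows that the deleted terms almost never matter. The remainder of the perturbation series is estimated in Section~\ref{pert}, and the volume is removed in Section~\ref{vol}. Section~\ref{ren} carries out the renormalization. We close with some comments on energy levels.

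\section{Setting and Notation}\label{set}

Until Section~\ref{ren} the lattice spacing is $1$. Let $L\ge4$ be even and $\T=(\Z/L\Z)^4$. We write $|x|$ for the maximum distance to the origin and $\br x=1+|x|$. A link field is a real function $A_\mu(x)$, $\mu=1,\dots,4$. Its forward differences are denoted by $\nabla A$, and $F_{\mu\nu}=\nabla_\mu A_\nu-\nabla_\nu A_\mu$.

Let $\HH$ be the space of link fields with mean zero in Landau gauge, $\sum_\mu(A_\mu(x)-A_\mu(x-e_\mu))=0$. Its norm is
\[
\|A\|^2=\sum_x\sum_{\mu<\nu}F_{\mu\nu}(x)^2=\|\nabla A\|_2^2 .
\]
If $a_Q$ is the mean of $a$ over a cube $Q$, Sobolev's inequality reads
\begin{equation}\label{sob}
\|a-a_Q\|_{\ell^4(Q)}\le C\|\nabla a\|_{\ell^2(Q)} .
\end{equation}
In particular $\|a\|_\infty\le\|a\|_4\le C\|a\|$ on $\HH$.

Let $\gamma_1,\dots,\gamma_5$ be the Hermitian Dirac matrices. The Dirac operator is
\begin{equation}
(D\psi)(x)=\frac12\sum_{\mu=1}^4\gamma_\mu\Big[e^{iA_\mu(x)}\psi(x+e_\mu)-e^{-iA_\mu(x-e_\mu)}\psi(x-e_\mu)\Big].
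\end{equation}
It is anti-Hermitian, anticommutes with $\gamma_5$, and has norm at most $4$. We put $G_s=(D+s)^{-1}$. A superscript $0$ refers to $A=0$. The Combes-Thomas argument \cite{CT} gives, for all $A$ and $0<s\le1$,
\begin{equation}\label{ct}
|G_s^{\,j}(x,y)|\le(2/s)^j e^{-cs|x-y|} .
\end{equation}
The reflection $\theta_\mu$ of the $\mu$-th coordinate acts isometrically on $\HH$. It transforms the kernel of $D$ into $\Theta_\mu D(\theta_\mu x,\theta_\mu y)\Theta_\mu^{-1}$, where $\Theta_\mu=\gamma_\mu\gamma_5$.

For bare charge $g$ and bare mass $m$, QED is the probability measure
\begin{equation}\label{mu}
d\mu(\phi)=\text{const.}\,\exp\big(-\tfrac12\|\phi\|^2-\Gamma(g\phi)\big)\,d\phi,\qquad \Gamma(A)=-\nu\log\det(D+m),
\end{equation}
on $\HH$, with expectation $\br{\,\cdot\,}_\mu$. The number $\nu>0$ is fixed, and the model describes $16\nu$ species of electrons. The choice $\nu=1/4$ is the staggered action \cite{STW}, and $\nu=1/16$ is its one-species version. Charge conjugation gives $\Gamma(-A)=\Gamma(A)$.

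By Wick's rule, Schwinger functions are expectations of polynomials in $\phi$ and in $G_m$, the latter evaluated at $A=g\phi$. A {\it monomial of degree $d$} is a product of $d$ factors of the following kinds:
\begin{itemize}
\item $\lambda(\phi)$ or $e^{i\lambda(\phi)}$, with $\lambda$ a real linear functional on $\HH$ of norm at most $1$;
\item a matrix element of $\br{x-y}^3G_m(x,y)$.
\end{itemize}

Throughout, $N$ is a large parameter. We write $X\lesssim Y$ if $X\le N^CY$ with a {\it universal} exponent $C$, for all $N$ above a threshold. The threshold may depend on $\nu$ and on the orders of the derivatives and moments involved. A quantity is {\it negligible} if it is $O(\exp(-N^{3/2}))$. We put
\[
R_s=N^2/s,\qquad \tau=N^{-\kappa},
\]
where $\kappa$ is a universal constant chosen large compared with all the exponents $C$. Primes denote derivatives with respect to $A\in\HH$.

We need three elementary sums. For cubes $Q$ of side at most $e^{2N}$,
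\begin{align}
\sum_z\br{x-z}^{-3}\br{z-y}^{-3}&\le C\br{x-y}^{-2},\label{c1}\\
\sum_{z\in Q}\br{x-z}^{-3}|a(z)|\br{z-y}^{-3}&\lesssim\|a\|_{\ell^4(Q)}\br{x-y}^{-3},\label{c2}\\
\sum_{|x_1|,\dots,|x_5|\le R}\br{x_1}^{-3}\br{x_1-x_2}^{-3}\cdots\br{x_4-x_5}^{-3}\br{x_5}^{-3}&\le CR^2 .\label{c3}
\end{align}
For (\ref{c2}), bound the smaller of the two weights by $8\br{x-y}^{-3}$ and use H\"older's inequality. The bound (\ref{c3}) is Young's inequality in $\ell^{6/5}$.

We also use the following standard facts. A differentiable function $X$ of a standard Gaussian process satisfies \cite{Pi}
\begin{equation}\label{pis}
\|X-\E X\|_p\le C\sqrt p\,\big\|\,|\mathcal DX|\,\big\|_p,\qquad p\ge2,
\end{equation}
where $\mathcal D$ is the Cameron-Martin gradient. A probability measure $\pi$ with density $e^{-U}$ and $U''\ge\frac12$ has covariance at most $2$ \cite{BL}. Moreover, any probability measure $\pi'$ can be coupled to $\pi$ with mean square distance at most $4\Ent(\pi'|\pi)$, where $\Ent$ is the relative entropy (Talagrand's inequality \cite{OV}).

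\section{Effective Action}\label{act}

In this section $e^{-N}\le m\le1$ and $mL\ge1$. There is no upper bound on $L$. We measure the local density of states of $D$ at scale $s$ by
\begin{equation}
w_s(x)=s^2\tr\,(s^2-D^2)^{-3}(x,x)=s^2\tr\,(G_s^3G_s^{*3})(x,x)\ge0 .
\end{equation}
By the spectral theorem,
\begin{equation}\label{mono}
w_1\le4,\qquad w_s\le16\,w_t\quad\text{for } s\le t\le2s .
\end{equation}
Since $sL\ge1$ for $s\geq m$, we have $w_s^0\le W_0$ with a universal constant $W_0\ge4$. Put $W=W_0+4$, and let $\DD$ be the set of numbers $2^{-j}$ in $[m,1]$.

We have $\det(D+m)=\det(m^2-D^2)^{1/2}$. Taylor's formula for $-\log(t-D^2)$ about $t=1$ therefore gives
\begin{equation}\label{dec}
\Gamma=\Gamma_1+\nu\int_m^1\Big(1-\frac{m^2}{s^2}\Big)^2s^3\sum_xw_s(x)\,ds,
\end{equation}
where
\[
\Gamma_1=\frac\nu2\Tr\Big[-\log(1-D^2)+\frac{1-m^2}{1-D^2}+\frac{(1-m^2)^2}{2(1-D^2)^2}\Big].
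\]
The set of good fields is the open set
\[
\G=\{A:\ w_t(y)<W_0+2\ \text{ for all } t\in\DD,\ y\in\T\}.
\]

\begin{thm}[{\bf Almost Convex Minorant}]\label{T1}
There is a smooth function $\tG$ on $\HH$, invariant under translations and reflections, such that
\[
\tG\le\Gamma,\qquad \tG=\Gamma\ \text{ on }\G,\qquad \sup_A\|\tG''(A)\|\lesssim1 .
\]
\end{thm}

The proof rests on two lemmas. The first shows that the density of states at finer scales controls the propagator.

\begin{lem}\label{L1}
Let $m\le s\le1$. If $w_t(u),w_t(v)\le W$ for all $t\in\DD$ with $t>s$, then $w_s(u)\le16W$ and
\begin{equation}\label{pt}
|G_s(u,v)|\lesssim\br{u-v}^{-3}.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{mono}), $w_t\le16W$ at $u$ and $v$ for all $t\in[s,1]$. Since $G_t$ is normal, Schwarz' inequality gives $|G_t^6(u,v)|\le16Wt^{-2}$. If $|u-v|>R_s$, then (\ref{pt}) follows from (\ref{ct}). Otherwise put $t_0=\min\{1,N^2/|u-v|\}\ge s$ and use
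\[
G_s=\sum_{j=0}^4(t_0-s)^jG_{t_0}^{j+1}+5\int_s^{t_0}(t-s)^4G_t^6\,dt .
\]
The kernel of the integral is at most $CWt_0^3$. That of the sum is at most $Ct_0^{-1}e^{-ct_0|u-v|}\le Ct_0^3$, by (\ref{ct}). Finally, $t_0^3\lesssim\br{u-v}^{-3}$.
\end{proof}

Let $Q_s(x)$ be the cube $|z-x|\le10R_s$, and define
\[
|a|_{s,x}^2=\sum_z\big(1+|z-x|/R_s\big)^{-5}|\nabla a(z)|^2 .
\]

\begin{lem}\label{L2}
If (\ref{pt}) holds for all $u,v\in Q_s(x)$, then for $a,b\in\HH$
\[
|w_s(x)'[a]|\lesssim|a|_{s,x},\qquad |w_s(x)''[a,b]|\lesssim|a|_{s,x}|b|_{s,x}.
\]
\end{lem}

\begin{proof}
Write $Q=Q_s(x)$. Since $w_s(x)$ is gauge invariant, we may add a gradient to $a$. If $sL\ge N^3$, we subtract the gradient of $a_Q\cdot(z-x)$, where the coordinates are cut along the hyperplanes opposite to $x$. If $sL<N^3$, we leave $a$ unchanged. In both cases (\ref{sob}) shows that the resulting field $\bar a$ satisfies
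\[
\|\bar a\|_{\ell^4(Q)}\lesssim|a|_{s,x},\qquad |\bar a(z)|\lesssim\br{z-x}^4|a|_{s,x}\quad\text{for all }z .
\]
We treat $b$ in the same way.

Because $G'[a]=-GD'[a]G$, each derivative of $w_s(x)$ is $s^2$ times a sum of closed chains through $x$. A chain has at most eight propagators and nearest-neighbor insertions bounded by $|\bar a|$, $|\bar b|$ or $|\bar a||\bar b|$. By (\ref{ct}), the chains with a vertex outside $Q$ contribute a negligible multiple of the claimed bound. In the others we sum over the insertions by (\ref{c2}). This leaves six propagators, and (\ref{c3}) gives the factor $Cs^2R_s^2\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
We begin with $\Gamma_1$ and show that
\begin{equation}\label{uv}
|\Gamma_1^{(k+2)}[a,b,c_1,\dots,c_k]|\le C_k\|a\|\|b\|\prod_i\|c_i\|_\infty .
\end{equation}
Expand $\Gamma_1$ in powers of $U=(16+D^2)/17$. The coefficient of $\Tr U^n$ is $O(n)$, and $\|U\|\le16/17$. The function $\tr U^n(x,x)$ is gauge invariant and depends only on the links within distance $n$ of $x$.

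If $n<L/8$, we may thus subtract constants from $a$ and $b$ and bound them on these links by (\ref{sob}). Summing over $x$ costs a factor $Cn^4$. If $n\ge L/8$, we use $\|a\|_\infty\le C\|a\|$ and $L^4\le Cn^4$. The $n$-th term is bounded by a power of $n$ times $(16/17)^n$, and (\ref{uv}) follows.

For $m\le s\le1$ and $x\in\T$ consider the set of pairs
\[
\mathcal C(s,x)=\{(t,y):\ t\in\DD,\ t\ge s,\ |y-x|\le30R_s-20R_t\}.
\]
It has at most $e^{5N}$ elements. If $(t,y)\in\mathcal C(s,x)$ or $(t,y)=(s,x)$, then $\mathcal C(s,x)$ contains all $(t',z)$ with $t<t'\in\DD$ and $z\in Q_t(y)$. Define
\begin{equation}\label{soft}
Y_{s,x}=\frac1{5N}\log\sum_{(t,y)\in\mathcal C(s,x)}e^{5Nw_t(y)} .
\end{equation}
It exceeds the maximum of the $w_t(y)$ in the sum by a number between $0$ and $1$.

Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ below $W-1$ and to $0$ above $W$. We define $\tG$ by (\ref{dec}), with $w_s(x)$ replaced by $\chi(Y_{s,x})w_s(x)$. The invariance is clear, and $\tG=\Gamma$ on $\G$. Since $w_s\ge0$, also $\tG\le\Gamma$.

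Where $Y_{s,x}\le W$, Lemmas~\ref{L1} and~\ref{L2} apply to $w_s(x)$ and to every $w_t(y)$ in (\ref{soft}). For these pairs $|a|_{t,y}\le C|a|_{s,x}$. The first derivative of $Y_{s,x}$ is a convex combination of the $w_t(y)'$. The second is a convex combination of the $w_t(y)''$ plus $5N$ times a covariance of the $w_t(y)'$. Hence, for every $A$,
\[
\big|\big(\chi(Y_{s,x})w_s(x)\big)''[a,a]\big|\lesssim|a|_{s,x}^2 .
\]
Now $\sum_x|a|_{s,x}^2\le CR_s^4\|a\|^2$ and $\int_m^1s^3R_s^4\,ds\le N^9$, which proves the theorem.
\end{proof}

Let $\tm$ be the measure (\ref{mu}) with $\tG$ in place of $\Gamma$. For $g\le\tau$ we have $g^2\|\tG''\|\le\frac12$, so $\tm$ is uniformly log-concave.

\section{Electron Propagator}\label{prop}

In this section and the next, $N=\log L$ and $1/L\le m\le1$. We call a random element $A$ of $\HH$ {\it admissible} if its law is invariant under translations and reflections, and if
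\begin{equation}\label{adm}
\|X(A)-\E X(A)\|_p\le C\tau\sqrt p\,\sup\|X'\|,\qquad p\ge2,
\end{equation}
for all smooth $X$, with a fixed universal constant $C$. Translation invariance gives $\E A=0$. Hence $\|A_\mu(x)\|_p\le C\tau\sqrt p$.

\begin{thm}[{\bf Electron Propagator}]\label{T2}
If $A$ is admissible, then $\mathbb P(A\notin\G)\le e^{-N^3}$, and for $m\le s\le1$
\begin{equation}\label{law}
\|G_s(x,y)-G_s^0(x,y)\|_6\lesssim\tau\br{x-y}^{-3}.
\end{equation}
\end{thm}

Put $s_*=N^3/L$ and consider first $s\ge s_*$. We call a kernel {\it localized} if it is bounded by $e^{O(N)}e^{-cs|x-y|}$. Let $X_\mu$ multiply kernels by $(x-y)_\mu\in(-L/2,L/2]$. Since $L\ge NR_s$, the operation $X_\mu$ obeys Leibniz' rule on localized kernels up to negligible terms. With $J_\mu=X_\mu D$ and $G=G_s$ we obtain the Ward identities
\begin{equation}\label{ward}
X_\mu G=-GJ_\mu G+\text{negligible},\qquad \{\gamma_5,G\}=2sG\gamma_5G .
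\end{equation}
By (\ref{c1}), the products on the right have no ultraviolet divergence. The next lemma says that the linearized identities determine the mean of $G$.

\begin{lem}\label{L3}
Let $s_*\le s\le1$, and let $\delta(x-y)$ be a localized kernel with $\delta(\theta_\mu x)=\Theta_\mu\delta(x)\Theta_\mu^{-1}$ for all $\mu$. Define
\[
E_\mu=X_\mu\delta+G^0J_\mu^0\delta+\delta J^0_\mu G^0,\qquad sE_5=\{\gamma_5,\delta\}-2s(G^0\gamma_5\delta+\delta\gamma_5G^0).
\]
If $\eta\ge\tau$ and $|E_i(x)|\le\eta\br x^{-2}$ for $i=1,\dots,5$, then $|\delta(x)|\lesssim\eta\br x^{-3}$.
\end{lem}

\begin{proof}
We set $\delta$ equal to zero for $|x|>R_s$ and work on $\Z^4$. By (\ref{ct}) the hypothesis persists with $2\eta$. Let $T=D^0+s$ and $\sigma=T\delta T$. Using $\gamma_5T=-T\gamma_5+2s\gamma_5$, we find
\begin{equation}\label{sig}
y_\mu\sigma(y)=(TE_\mu T)(y),\qquad\{\gamma_5,\sigma\}=-sTE_5T .
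\end{equation}
We recover $\delta$ from
\[
\delta(x)=\sum_y\K(x-y)[\sigma(y)],\qquad\K(z)[B]=\sum_uG^0(u)BG^0(z-u).
\]

In this proof $\nabla f$ stands for the symmetric differences $f(\cdot+e_\mu)-f(\cdot-e_\mu)$, which are the ones occurring in $T$. They have the symbols $2i\sin p_\mu$. The derivatives of order $j$ of the symbol of $G^0$ are bounded by $C(s+|\sin p|)^{-1-j}$. A dyadic decomposition in $s+|\sin p|$ therefore yields
\begin{equation}\label{K}
|\nabla^j\K(z)|\le C\br z^{-2-j}(1+s|z|)^{-3},\qquad j\le2 .
\end{equation}

Fix $x$ and put $r=\br x$. Let $\chi_r$ be a cut-off function, smooth on the scale $r$ and even in each coordinate, equal to $1$ for $|y|\le r/4$ and to $0$ for $|y|\ge r/2$. Let $[y]\in\{0,1\}^4$ be the class of $y$ modulo $2$, and split
\[
\K(x-y)=\chi_r(y)\K(x-[y])+\Phi(y).
\]

{\it First term.} It contributes $\sum_c\K(x-c)[\sigma_c]$, where $\sigma_c=\sum_{[y]=c}\chi_r(y)\sigma(y)$. By reflection symmetry $\sigma_c$ commutes with the four matrices $\Theta_\mu$, which generate the full matrix algebra. So $\sigma_c$ is a scalar, and $2\sigma_c\gamma_5=\{\gamma_5,\sigma_c\}$. The second identity in (\ref{sig}) and summation by parts give $|\sigma_c|\le Cs\eta(1+sr)^2$. By (\ref{K}) the contribution is at most $C\eta r^{-3}$.

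{\it Second term.} Since $\Phi(0)=0$, we can write $\Phi(y)=\sum_\mu y_\mu\Psi_\mu(y)$ with $\Psi_\mu=y_\mu\Phi/(y\cdot y)$. By the first identity in (\ref{sig}) and summation by parts, the contribution is at most
\[
C\eta\sum_y\br y^{-2}I(y),\qquad I=\sum_{j=0}^2s^{2-j}|\nabla^j\Psi| .
\]
Note that $\nabla$ annihilates functions of $[y]$. For $|y|\le r/8$, (\ref{K}) gives $|\nabla^j\Phi|\le Cr^{-3}\br y^{1-j}(1+sr)^{-3}$, and hence $I\le Cr^{-3}\br y^{-2}$. For $|y|>r/8$ it gives
\[
I\le C\sum_{l=0}^2\br y^{-1-l}\br{x-y}^{l-4}.
\]
The sum over $y$ is at most $Cr^{-3}\log(2+r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We show by induction on $j$ that, for $t=2^{-j}\in\DD$,
\begin{equation}\label{ind}
\mathbb P\big(w_{t'}(y)\ge W_0+2\ \text{ for some }y\text{ and some } t'\in\DD,\ t'\ge t\big)\le je^{-2N^3}.
\end{equation}
For $j=0$ this is (\ref{mono}). Assume (\ref{ind}), and let $\max\{t/2,m\}\le s\le1$.

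{\it Fluctuations.} Define $Y$ as in (\ref{soft}), but summing over all $y\in\T$ and all $t'\in\DD$ with $t'\ge t$. Put $\vartheta=\chi(Y)$. Then $\vartheta=1$ outside the event in (\ref{ind}). On the support of $\vartheta$, Lemma~\ref{L1} gives (\ref{pt}) for all $u,v$. By Lemma~\ref{L2} and (\ref{c2}),
\[
\|(\vartheta w_s(x))'\|\lesssim1,\qquad\|(\vartheta G_s(x,y))'\|\lesssim\br{x-y}^{-3}
\]
everywhere on $\HH$. Since $|G_s|\le L$, the event $\vartheta\ne1$ contributes negligibly to $L^6$ norms. Thus (\ref{adm}) implies
\begin{equation}\label{fl}
\|G_s(x,y)-\E G_s(x,y)\|_6\lesssim\tau\br{x-y}^{-3}.
\end{equation}

{\it Mean.} Let $s\ge s_*$. Put $\Delta=G_s-G_s^0$, $\delta=\E\Delta$ and $d(s)=\max_x\br x^3|\delta(x)|$. Taking expectations in (\ref{ward}), we get, up to negligible terms,
\[
E_\mu=-\E[\Delta J_\mu^0\Delta]-\E[G(J_\mu-J^0_\mu)G],\qquad E_5=2\,\E[\Delta\gamma_5\Delta].
\]
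By (\ref{fl}) and (\ref{c1}), Lemma~\ref{L3} applies with $\eta\lesssim\tau+d(s)^2$. Therefore $d(s)\lesssim\tau+d(s)^2$. The function $d$ is continuous, and $d(1)\le C\tau$ by the resolvent identity and (\ref{ct}). For large $\kappa$ it follows that $d(s)\lesssim\tau$, which gives (\ref{law}).

For $s<s_*$ we use instead
\begin{equation}\label{low}
G_s-G_s^0=M(G_{s_*}-G_{s_*}^0)M^0,\qquad M=1+(s_*-s)G_s .
\end{equation}
Since $s_*\br x^{-2}\lesssim\br x^{-3}$ on $\T$, (\ref{law}) follows from the case $s=s_*$ by (\ref{c1}).

{\it Next scale.} By (\ref{law}), H\"older's inequality and (\ref{c3}), we have $\E|w_s(x)-w^0_s|\lesssim\tau$. Here chains leaving $Q_s(x)$ are again negligible. Hence $\E[\vartheta w_s(x)]\le W_0+1$. By (\ref{adm}) with $p=3N^3$ and Markov's inequality,
\[
\mathbb P\big(\vartheta w_s(x)\ge W_0+2\big)\le e^{-3N^3}.
\]
Taking $s=t/2$ and summing over $x$ proves (\ref{ind}) for $j+1$.

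Each step starts from the same threshold $W$, so the exponents do not deteriorate. There are at most $2N$ steps, and the last one gives (\ref{law}) for all $s\ge m$.
\end{proof}

\section{Perturbation Series}\label{pert}

On a fixed lattice, the expectation of a monomial $O$ is a smooth function of $g$. Its Taylor coefficients $O_k$ are the usual sums of Feynman graphs.

\begin{thm}[{\bf Remainder Estimate}]\label{T3}
Let $O$ be a monomial of degree $d$. If $1/L\le m\le1$ and $0\le g\le(\log L)^{-\kappa}$, then for every $n\geq 0$
\begin{equation}\label{rem}
\Big|\br O_\mu-\sum_{k<n}O_kg^k\Big|\le Cg^n(\log L)^{\kappa(n+d)},\qquad |O_n|\le C(\log L)^{\kappa(n+d)} .
\end{equation}
The constant $C$ depends only on $n$, $d$ and $\nu$.
\end{thm}

\begin{proof}
For bounded $L$ this is Taylor's theorem, so we may assume that $N$ is large.

{\it Langevin equation.} We realize the measures $\tm$, $0\le g\le\tau$, on one probability space. Let $\xi$ be a standard Brownian motion in $\HH$, and solve
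\begin{equation}\label{lan}
\phi_t=\sqrt2\int_0^te^{u-t}\,d\xi_u-g\int_0^te^{u-t}\,\tG'(A_u)\,du,\qquad A_t=g\phi_t .
\end{equation}
By uniform convexity the law of $\phi_t$ converges to $\tm$, together with all moments. The operator $B_t=\mathcal D\phi_t$ satisfies
\begin{equation}\label{B}
B_t=B_t^0-g^2\int_0^te^{u-t}\,\tG''(A_u)B_u\,du,
\end{equation}
where $\|B_t^0\|\le1$ and $B^0_t$ does not depend on $g$. Thus $\|B_t\|\le2$. By (\ref{pis}), $A_t$ is admissible for every $t$, and so is $g\phi$ under $\tm$.

Put $\partial=\tau\,d/dg$. The derivatives of order $k$ of $\tG$ are bounded by $e^{C_kN}$. When we apply $\partial^k$ to (\ref{lan}) and (\ref{B}), the highest derivative appears on the right only with the factor $g^2\tG''$. By induction, the $L^p$ norms of $\partial^k\phi_t$ and $\partial^kB_t$ are at most $(pe^N)^{C_k}$, uniformly in $t$.

Take $p=qN$ with $q\ge1$ fixed. These crude bounds have two consequences. The kernel $\partial^kG_s$ is localized in $L^p$, and by Theorem~\ref{T2} the event $A_t\notin\G$ contributes negligibly to all the norms below.

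{\it Derivatives in the charge.} For $k\ge1$ define
\begin{gather*}
u_k=\sup_t\Big\|\max_{x,\mu}|\partial^kA_{t,\mu}(x)|\Big\|_p,\qquad b_k=\sup_t\big\|\,\|\partial^kB_t\|\,\big\|_p,\\
z_k=u_k+\sup_{t,s}\Big\|\max_{x,y}\br{x-y}^3|\partial^kG_s(x,y)|\Big\|_p .
\end{gather*}
Since $p\ge\log L$, the maxima can be taken outside the norms at the cost of a factor $e^8$. We claim that
\begin{equation}\label{claim}
z_k+b_k\le\tau^{1/2}\qquad\text{for all $k,q$ and all }N\ge N(k,q).
\end{equation}
Assume this for all orders below $k$ and all $q$. By H\"older's inequality, a product of two or more of these lower derivatives is then $O(\tau)$ in $L^p$.

On $\G$ we have $\tG=\Gamma$, and (\ref{pt}) holds. The expressions for $G_s(x,y)'$ and $w_s(x)''$ are multilinear in a bounded number of propagators and link factors $e^{\pm iA}$. We apply Leibniz' rule and estimate each term by (\ref{c2}), by the proof of Lemma~\ref{L2}, and by (\ref{uv}). The result is
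\begin{equation}\label{hess}
\big\|\,\|\partial^k\tG''(A_t)\|\,\big\|_p+\br{x-y}^3\big\|\,\|\partial^kG_s(x,y)'\|\,\big\|_p\lesssim z_k+\tau .
\end{equation}
The exponent does not depend on $k$, because the number of propagators does not. The same quantities with fewer derivatives are $\lesssim1$.

Now apply $\partial^k$ to (\ref{B}). All derivatives of $g^2$ are at most $2\tau^2$, and the term $g^2\tG''\partial^kB$ contributes at most $b_k/2$. Hence
\begin{equation}\label{bk}
b_k\lesssim\tau^2(1+z_k).
\end{equation}
The field $\partial^kA_t$ has mean zero and gradient $\partial^k(gB_t)$. By (\ref{pis}),
\begin{equation}\label{uk}
u_k\lesssim\tau(1+b_k).
\end{equation}
Similarly, $\mathcal DG_s=G_s'\circ gB_t$, so (\ref{pis}) and (\ref{hess}) give
\begin{equation}\label{gk}
\|\partial^kG_s(x,y)-\E\,\partial^kG_s(x,y)\|_p\lesssim\tau(1+z_k+b_k)\br{x-y}^{-3}.
\end{equation}

For the mean, let $s\ge s_*$ and $\delta=\E\,\partial^kG_s$. Applying $\partial^k$ to (\ref{ward}), we find
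\[
E_\mu=-\E\big[(GJ_\mu-G^0J_\mu^0)\,\partial^kG+\partial^kG\,(J_\mu G-J^0_\mu G^0)+G(\partial^kJ_\mu)G\big]+\dots,
\]
where the omitted terms are negligible or have at least two differentiated factors. The formula for $E_5$ is the same, with $-2\gamma_5$ in place of $J_\mu$. By (\ref{law}) and (\ref{c1}), Lemma~\ref{L3} applies with $\eta\lesssim\tau z_k+u_k+\tau$. The range $s<s_*$ reduces to $s=s_*$ by differentiating $\partial G_s=M(\partial G_{s_*})M$, with $M$ as in (\ref{low}).

Together with (\ref{bk})--(\ref{gk}) this shows that $z_k+b_k\lesssim\tau(1+z_k+b_k)$. The left side is finite, so $z_k+b_k\lesssim\tau$, and (\ref{claim}) follows.

{\it Conclusion.} By (\ref{pis}), $\|\partial^k\lambda(\phi_t)\|_p\le C\sqrt p\,b_k\le1$ for $k\ge1$. For $k=0$ every factor of $O$ is $\lesssim1$ in $L^p$. Hence
\[
|\partial^k\,\E\,O(\phi_t)|\le CN^{\kappa d}
\]
for every $k$, uniformly in $t$ and $g\le\tau$. We apply Taylor's formula and let $t\to\infty$ along a subsequence. This gives (\ref{rem}) for $\tm$, with some coefficients in place of the $O_k$.

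Up to normalization, $\mu$ has the density $e^{\tG-\Gamma}$ with respect to $\tm$. This density is at most $1$, and it equals $1$ for $g\phi\in\G$. With $\varepsilon=\tm(g\phi\notin\G)\le e^{-N^3}$ we therefore have
\begin{equation}\label{cmp}
|\br O_\mu-\br O_{\tm}|\le C\varepsilon^{1/2}N^{\kappa d}.
\end{equation}
If $g\ge e^{-N^2}$, then $\varepsilon\le g^{2n}$. If $g<e^{-N^2}$, we note that $\G$ contains a ball of radius $e^{-CN}$. Markov's inequality then gives $\varepsilon\le C(ge^{CN})^{4n}\le g^{2n}$ as well. So (\ref{rem}) holds for $\mu$. Letting $g\to0$ identifies the coefficients as the $O_k$.
\end{proof}

\section{Infinite Volume}\label{vol}

In a very large volume the field is not in $\G$. We show next that the regions responsible are too sparse to affect the electromagnetic field.

Let $f_{\mu\nu}$ be a real function on $\Z^4$, and let $F(f)=\sum_{x\in\Z^4}\sum_{\mu<\nu}f_{\mu\nu}(x)F_{\mu\nu}(x)$, where $F$ is the periodic field strength of $\phi$. Put $\ZZ_L=\br{e^{iF(f)}}_\mu$, and denote its Taylor coefficients in $g$ by $\ZZ_{L,k}$.

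\begin{thm}[{\bf Infinite Volume}]\label{T4}
Let $\|f\|_2\le d-1$ with $d$ an integer, let $0<m\le1$, and let $r\ge\max\{3,\,1/m,\,\sum_x\br x|f(x)|\}$. The limits $\ZZ_{\infty,k}=\lim_L\ZZ_{L,k}$ exist and are bounded by $C(\log r)^{\kappa(k+d)}$. For $g\le(\log r)^{-2\kappa}$,
\[
\limsup_{L\to\infty}\Big|\ZZ_L-\sum_{k<n}\ZZ_{\infty,k}\,g^k\Big|\le Cg^n(\log r)^{\kappa(n+d)} .
\]
The constants depend only on the order, on $d$ and on $\nu$.
\end{thm}

\begin{proof}
The main step is to find a universal $\beta>0$ such that, for large $L$,
\begin{equation}\label{LL}
|\ZZ_{L'}-\ZZ_L|\le L^{-\beta}\qquad\text{if } L'\ge L\ge r^{1/\beta}\ \text{ and }\ g\le(\log L)^{-\kappa}.
\end{equation}
We define $\tG$ on both tori with the same $N=\log L$. Put $\rho=L^{3\beta}\ge r^3$ and $\zeta=L^{-1/5}$.

{\it Locality.} By (\ref{dec}), $\Gamma$ and $\tG$ are sums of translates of gauge invariant densities $h$ and $\tilde h$, both bounded by $\rho^C$. For link fields $A$ and $A'$ on either torus,
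\begin{equation}\label{loc}
|h(A)-h(A')|+|\tilde h(A)-\tilde h(A')|\le\rho^C\|\nabla A-\nabla A'\|_{\ell^2(|x|\le\rho)}+L^{-1}.
\end{equation}
To see this, remove the mean of $A-A'$ on the cube $|x|\le\rho$ by a gauge transformation. By (\ref{ct}), restricting $D$ to this cube changes the densities by $\rho^Ce^{-cm\rho}$. Then use the resolvent identity, (\ref{sob}), and the fact that (\ref{soft}) is $1$-Lipschitz in the maximum norm.

{\it Trial measure.} Let $(L_1,L_2)$ be $(L,L')$ or $(L',L)$. Take $L_2^4$ copies of the first torus and $L_1^4$ copies of the second, so that both unions have $V=L_1^4L_2^4$ sites. In each union choose the same number of disjoint cubes of side $K=\lfloor\sqrt L\rfloor$, covering all but $CV/K$ sites, and identify corresponding cubes.

The divergence-free fields supported in the interiors of these cubes form a space $\HH_0$. It is contained isometrically in the field spaces of both unions, with codimension at most $CV/K$. Let $\phi$ have the product law $\tm_{L_1}^\otimes$ on the first union. On the second union, let $\phi'$ be the projection of $\phi$ onto $\HH_0$ plus an independent standard Gaussian vector in $\HH_0^\perp$. Call its law $\pi$.

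Taking a marginal decreases relative entropy. Hence, with $\pi_0$ the standard Gaussian measure on either space,
\begin{equation}\label{ent}
\Ent(\pi|\pi_0)\le\Ent(\tm_{L_1}^\otimes|\pi_0).
\end{equation}
Since $\tm$ has mean zero and covariance at most $2$, the expectation of $\sum|\nabla\phi-\nabla\phi'|^2$ over the cubes is at most $CV/K$. Use (\ref{loc}) at the sites farther than $\rho$ from the boundary of their cube. For small $\beta$, the mean densities of $\Gamma$ and $\tG$ under $\pi$ are then within $\zeta$ of those under $\tm_{L_1}$.

{\it Entropy.} Let $e_L=-L^{-4}\log\int e^{-\Gamma(g\phi)}d\pi_0$, and define $\tilde e_L$ in the same way with $\tG$. By (\ref{ent}),
\[
0\le\Ent(\pi|\tm_{L_2}^\otimes)=\Ent(\pi|\pi_0)+\br{\tG}_\pi-V\tilde e_{L_2}\le V(\tilde e_{L_1}-\tilde e_{L_2}+\zeta).
\]
The two choices of $(L_1,L_2)$ give $|\tilde e_L-\tilde e_{L'}|\le\zeta$. From now on $(L_1,L_2)=(L,L')$, so that $\Ent(\pi|\tm_{L'}^\otimes)\le2\zeta V$.

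By Theorem~\ref{T2}, $h-\tilde h$ has negligible mean under $\tm_L$. Using $\pi$ in the Gibbs variational principle for $\Gamma$, we get $e_{L'}\le\tilde e_L+2\zeta$. Since $\Gamma\ge\tG$,
\[
\Ent(\mu_{L'}|\tm_{L'})=L'^4(e_{L'}-\tilde e_{L'})-\br{\Gamma-\tG}_{\mu_{L'}}\le3\zeta L'^4 .
\]

Talagrand's inequality now couples both $\pi$ and $\mu_{L'}^\otimes$ to $\tm_{L'}^\otimes$. In particular $|\nabla\phi(0)|^2$ has bounded mean under $\mu_{L'}$. Composing the couplings, we couple $\mu_{L'}^\otimes$ to $\tm_L^\otimes$ so that the gradients in the cubes differ by at most $C\zeta$ per site in mean square.

Average $e^{iF(f)}$ over all translates, and cut $f$ at distance $\rho$. We obtain
\[
|\ZZ_{L'}-\br{e^{iF(f)}}_{\tm_L}|\le Cr\big(\zeta^{1/2}+\rho^{-1}+\rho/K\big)\le CL^{-2\beta}.
\]
With (\ref{cmp}), this proves (\ref{LL}).

{\it Coefficients.} For $L\ge r^{1/\beta}$, the function $e^{iF(f)}$ is a monomial of degree $d$. Let $L\le L'\le L^2$ and $g_1=L^{-\beta/n}$. By (\ref{LL}) and Theorem~\ref{T3}, the polynomial $\sum_{k<n}(\ZZ_{L',k}-\ZZ_{L,k})g^k$ is bounded by $CN^Cg_1^n$ on $[0,g_1]$. Its coefficients are therefore at most $CN^Cg_1$. Summing along $L,L^2,L^4,\dots$ shows that the limits exist and that
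\[
|\ZZ_{L,k}-\ZZ_{\infty,k}|\le CL^{-\beta/2n},\qquad k<n .
\]
Taking $L$ of order $r^{1/\beta}$ gives the bound on $\ZZ_{\infty,k}$.

For the remainder we may assume that $g$ is small. Put $n'=2n+d$ and take $L$ of order $(r/g)^{2n'^2/\beta}$. Then $(\log L)^\kappa\le Cg^{-1/2}$, so (\ref{LL}) and Theorem~\ref{T3} apply. The remainder after $n'$ terms is at most $Cg^{n'-(n'+d)/2}=Cg^n$. The terms with $n\le k<n'$ obey the stated bound.
\end{proof}

\section{Renormalization}\label{ren}

We now pass to physical units, in which the lattice spacing is $1/\Lambda$ and the renormalized mass is $1$. Let $g_R$ be the renormalized charge and $\alpha=g_R^2/4\pi$. Given $Z_2,Z_3,Z_m$, we choose the bare parameters
\begin{equation}\label{bare}
g=Z_3^{-1/2}g_R,\qquad m=\frac{Z_m}{Z_2\Lambda}.
\end{equation}
The renormalized photon field is $Z_3^{-1/2}\Lambda\phi(\Lambda x)$, and the renormalized electron propagator is $Z_2^{-1}\Lambda^3G_m(\Lambda x,\Lambda y)$. Equivalently, the action density is
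\[
\tfrac14Z_3F^2+\bar\psi(Z_2D+Z_m)\psi,
\]
where $D$ carries the charge $g_R$. Integrals against test functions mean lattice sums with weight $\Lambda^{-4}$.

We consider two kinds of renormalized Schwinger functions $S(g_R,\Lambda)$:
\begin{itemize}
\item[(a)] Any limit point, as $L\to\infty$, of the generating functional $\br{e^{iF(f)}}_\mu$ of the renormalized field strength. Here $f$ is a real Schwartz function whose Fourier transform has compact support.
\item[(b)] On a torus of fixed side $L/\Lambda\ge2$, the expectation of any product of renormalized photon fields and electron propagators, smeared with trigonometric polynomials.
\end{itemize}

\begin{thm}[{\bf Removal of the Cut-off}]\label{main}
There are a universal constant $\delta>0$ and formal series
\[
Z_i=1+\sum_{l\ge1}Z_i^{(l)}(\Lambda)\,g_R^l,\qquad |Z_i^{(l)}(\Lambda)|\le C_l(\log\Lambda)^l,\qquad i=2,3,m,
\]
with the following property. Let $S$ be as in (a) or (b), let $n\ge1$, and truncate the $Z_i$ at a sufficiently high order, depending on $S$ and $n$. Then for small $g_R$ and all $2\le\Lambda\le\exp(g_R^{-\delta})$,
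\begin{equation}\label{final}
\Big|S(g_R,\Lambda)-\sum_{k<n}S_k\,g_R^k\Big|\le C\big(g_R^n+\Lambda^{-1/2}\big).
\end{equation}
The constant $C$ does not depend on $g_R$ or $\Lambda$. The numbers $S_k$ do not depend on $\Lambda$ or $n$. They are the coefficients of the renormalized perturbation series of continuum QED with $16\nu$ electron species, in the scheme defined below.
\end{thm}

In particular, any two cut-offs between $g_R^{-2n}$ and $\exp(g_R^{-\delta})$ give the same Schwinger functions up to $O(g_R^n)$.

We first construct the $Z_i$, working with formal series in $g_R$ on the infinite lattice. Their coefficients, and those of $S$, will be polynomials in $\nu$ of bounded degree. By interpolation it is enough to treat integer $\nu$, that is, $\nu$ copies of the Grassmann fields $\bar\psi,\psi$.

Let $C(k)$ and $G^0(p)$ be the free propagators, with photon Fourier transforms taken at the midpoints of links. Put $\hat k_\mu=2\Lambda\sin(k_\mu/2\Lambda)$ and $\bar p_\mu=\Lambda\sin(p_\mu/\Lambda)$. Fix a smooth radial $\chi_0$, equal to $1$ on the unit ball and to $0$ outside radius $2$. Fix also a smooth $\theta$ with $\theta(1)=0$ and $\theta(M)=1$ for $M\ge2$. For $M\ge1$, let $\mathcal P_M$ be the covariance consisting of
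\[
\big(1-\chi_0(\hat k/M)\big)C(k)\qquad\text{and}\qquad\big(1-\theta(M)\chi_0(\bar p/M)\big)G^0(p).
\]
Define $e^{-\LL^M}$ as the Gaussian convolution, with covariance $\mathcal P_M$, of the exponential of minus the interaction, counterterms included. It obeys Polchinski's equation \cite{Po}
\begin{equation}\label{pol}
\partial_M\LL=\tfrac12\br{\nabla,\dot{\mathcal P}\nabla}\LL-\tfrac12\br{\nabla\LL,\dot{\mathcal P}\nabla\LL},
\end{equation}
where $\nabla$ is now the derivative in the fields and the dot is $\partial_M$.

Let $\LL_{l,n}$ be the vertex function of order $g_R^l$ with $n=n_A+n_\psi\ge2$ photon and electron legs. It is smooth in the momenta, and it vanishes unless $l\ge1$ and $n\le l+2$. Vertices with one leg never enter (\ref{pol}). We measure each electron momentum from one of the $16$ zeros of $\bar p$, and regard the choice of zero as a species index.

We also split all vertices and propagators into their even ($\epsilon=0$) and odd ($\epsilon=1$) parts under $\psi\to\gamma_5\psi$, $\bar\psi\to-\bar\psi\gamma_5$. The mass term is odd. To a momentum derivative $\partial^w\LL_{l,n}$ of such a part we assign the degree
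\[
\omega=4-n_A-\tfrac32n_\psi-|w|-\epsilon .
\]

{\it Renormalization conditions.} At $M=1$ the electrons are integrated out completely, so gauge invariance is intact. We use it to fix all terms with $\omega\ge0$ at zero momentum.

The pure photon vertices vanish for odd $n$, and are transversal:
\[
\sum_\mu\hat k_\mu\LL_{\mu\dots}(k,\dots)=0 .
\]
Differentiating at $k=0$ shows that they vanish when any one momentum is zero. By transversality and lattice symmetry, the second order Taylor polynomial of the two-photon vertex is a multiple of $k^2\delta_{\mu\nu}-k_\mu k_\nu$. We choose $Z_3$ so that this multiple is zero.

By lattice symmetry, the first order Taylor polynomial of $\LL_{\bar\psi\psi}$ at $p=0$ is a combination of $1$ and $\gamma\cdot p$. We choose $Z_m$ and $Z_2$ so that it vanishes. All three choices are possible, since $Z_i^{(l)}$ enters $\LL_{l,2}$ additively.

A constant photon field $b$ replaces $p$ by $p+g_Rb$ in the full propagator $G^0-G^0\LL_{\bar\psi\psi}G^0$. Differentiating in $b$, we find that the electron-photon vertex at zero momentum equals $ig_R\gamma_\mu$ exactly. The other species follow from the symmetries that multiply $\psi(x)$ by $\Theta_\mu$ and by a sign alternating in the direction $\mu$. Thus {\it at $M=1$ and zero momentum, all terms with $\omega\ge0$ have values independent of $\Lambda$.}

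\begin{lem}\label{L4}
We have $|Z_i^{(l)}|\le C(\log\Lambda)^l$. Given $l,w,K$, there is $\varepsilon>0$ such that for $1\le M\le\varepsilon\Lambda$ and momenta at most $KM$,
\begin{equation}\label{f1}
|\partial^w\LL_{l,n}|\le CM^\omega(\log\Lambda)^{l+2-n}.
\end{equation}
If $\LL'$ belongs to a cut-off $\Lambda'\in[\Lambda,2\Lambda]$, then also
\begin{equation}\label{f2}
|\partial^w(\LL_{l,n}-\LL'_{l,n})|\le C\frac M\Lambda M^\omega(\log\Lambda)^C .
\end{equation}
\end{lem}

\begin{proof}
We use induction upward in $l$ and, for fixed $l$, downward in $n$. The right side of (\ref{pol}) for $\LL_{l,n}$ involves only $\LL_{l,n+2}$ and vertices of lower order. Finitely many values of $w$ and $K$ are needed. We take $\varepsilon$ so small that the momenta, measured as above, are conserved exactly.

The kernel $\dot{\mathcal P}$ is supported at momenta $O(M)$. Its derivatives are bounded by $CM^{-3-|w|}$ for photons and by $CM^{-2-|w|-\epsilon}$ for electrons. Hence $\partial^w$ of the two terms in (\ref{pol}) is bounded by
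\[
CM^{\omega-1}(\log\Lambda)^{l-n}\qquad\text{and}\qquad CM^{\omega-1}(\log\Lambda)^{l+2-n},
\]
respectively. Near zero momentum the second term vanishes for $M\ge2$. For $\omega\ge0$, integrating upward from $M=1$ therefore proves (\ref{f1}) at zero momentum.

At $M=\varepsilon\Lambda$, the vertex $\LL_{l,n}$ is a finite sum of Feynman integrals whose propagators and vertices are smooth on the scale $\Lambda$. By scaling it satisfies (\ref{f1}), provided the counterterms occurring in it obey their bounds. For $n>2$ these are of lower order. For $n=2$ the only new ones are the additive terms $Z_i^{(l)}$. They are the differences between terms with $\omega=0$ at zero momentum, which we have just bounded, and the remaining graphs. This gives the bound on $Z_i^{(l)}$.

For $\omega\le-1$ we now integrate downward from $\varepsilon\Lambda$. For $\omega\ge0$ we pass to non-zero momenta by Taylor's formula. This proves (\ref{f1}).

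For (\ref{f2}) we subtract the two equations. The two kernels $\dot{\mathcal P}$ differ by $CM/\Lambda$ times their bounds. By induction, the right side of the difference equation is thus at most $C\Lambda^{-1}M^\omega(\log\Lambda)^C$.

For $\omega\ge0$ the difference vanishes at $M=1$ and zero momentum, and we integrate upward. For $\omega\le-1$ it is at most $C\Lambda^\omega(\log\Lambda)^C$ at $\varepsilon\Lambda$, by (\ref{f1}), and we integrate downward. Taylor's formula completes the proof as before.
\end{proof}

The same proof gives (\ref{f2}) if $\LL'$ solves (\ref{pol}) with continuum propagators, the same conditions at $M=1$, and no terms of negative degree at $\varepsilon\Lambda$. This is the flow equation definition of renormalized continuum QED (cf.\ \cite{KK}), and it identifies the limits found below.

It remains to integrate over the soft photons.

\begin{lem}\label{L5}
Let $\mathcal V(k_1,\dots,k_n)$, $n$ even, be a smooth transversal photon vertex with the lattice symmetries, or a difference of two such vertices for different $\Lambda$. For bounded momenta, $|\mathcal V|\le C\prod_{i=1}^n|k_i|$, where $C$ is controlled by the derivatives of $\mathcal V$ of order $n$.
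\end{lem}

\begin{proof}
For $n=2$, $\mathcal V$ is even and vanishes at zero. Let $n\ge4$, let $k_n$ be the largest momentum, and take the others as independent variables. Since $\mathcal V$ vanishes when one of them does,
\[
\mathcal V_{\mu_1\dots\mu_n}=\sum_\rho k_{1,\rho_1}\cdots k_{n-1,\rho_{n-1}}\,T_{\rho\mu}(k)
\]
with smooth $T$. Transversality in the $i$-th leg, $i<n$, makes $T(0)$ antisymmetric in $(\rho_i,\mu_i)$. Transversality in the last leg makes it antisymmetric in each pair $(\rho_i,\mu_n)$. So $T(0)$ is totally antisymmetric in $2n-1>4$ indices, and vanishes. Hence $|T(k)|\le C|k_n|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $\Lambda$ is large. Let $S_k^\Lambda$ be the coefficient of $g_R^k$ in the formal expansion of $S$.

{\it Convergence of the coefficients.} We claim that
\begin{equation}\label{cauchy}
|S_k^\Lambda-S_k^{\Lambda'}|\le C\Lambda^{-1/2}\qquad\text{for }\Lambda\le\Lambda'\le2\Lambda .
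\end{equation}
In case (a), a Gaussian shift writes $S$ as the free generating functional times a series of Feynman graphs. Their vertices are the photon vertices of $\LL^{M=1}$. Their lines are $\chi_0(\hat k)C(k)$, and their external legs are bounded by $C|\hat f(k)|/|k|$.

All momenta are bounded. By Lemma~\ref{L5} the vertices cancel the singularity of every line and leg, so the integrands are bounded. For fixed $\Lambda$, the finite-volume vertices differ from these by $O(L^{-j})$ for every $j$, and lines of momentum zero contribute nothing. The finite-volume coefficients are therefore Riemann sums that converge to these integrals. Now (\ref{f2}) and Lemma~\ref{L5} give (\ref{cauchy}).

In case (b) we stop the flow at $M=\Lambda^\sigma$. By Poisson summation, the vertices on the torus differ from those on the infinite lattice by less than any power of $1/\Lambda$. The remaining integration gives a sum of at most $CM^C$ products of vertices and bounded propagators. By Lemma~\ref{L4}, the two sums differ by at most $CM^C\Lambda^{-1}(\log\Lambda)^C$, where $C$ depends on $k$ and $S$. A small $\sigma$ gives (\ref{cauchy}).

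Summing (\ref{cauchy}) over dyadic cut-offs, we obtain limits $S_k$ with $|S_k^\Lambda-S_k|\le C\Lambda^{-1/2}$.

{\it Remainder.} Put $N=\log\Lambda$ and $\kappa'=2\kappa+3$. In case (a) the test function in lattice units is $Z_3^{-1/2}\Lambda^{-2}f(x/\Lambda)$. It has bounded $\ell^2$ norm, and Theorem~\ref{T4} applies with $r=O(\Lambda^3)$. In case (b) the observable is a combination of monomials with bounded total weight, by (\ref{sob}) and the local integrability of $|x|^{-3}$. So Theorem~\ref{T3} applies.

Let $d$ be the degree that occurs, put $n'=2n+d$, and truncate the $Z_i$ at order $n'$. Let $P$ be the sum of the first $n'$ terms of the bare series, evaluated at (\ref{bare}). For $g_R\le N^{-\kappa'}$ we have $|Z_i-1|\le CN^{-2}$, and thus
\[
|S-P|\le Cg_R^{n'}N^{\kappa(n'+d)} .
\]

We must re-expand $P$ in $g_R$. The coefficient of $g^k$ is holomorphic in $m$ in the disc $|\Lambda m-1|<\frac12$, and bounded there by $\Lambda^C$. In case (a) this follows from Lemma~\ref{L5}, applied to the vertices of $\Gamma$ itself. On the real diameter the coefficient is bounded by $CN^{\kappa(k+d)}$. By the two-constants theorem, the latter bound persists for complex $m$ with $|\Lambda m-1|\le1/N$.

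It also persists for complex $Z_2,Z_3$ near $1$. Indeed, the dependence on the field normalizations is a polynomial of bounded degree, multiplied in case (a) by the free generating functional.

Hence $P$ is holomorphic in $g_R$ and bounded by $CN^{\kappa d}$ for $|g_R|\le N^{-\kappa'}$. Its Taylor coefficients of order $k<n'$ are the $S_k^\Lambda$. Choose $\delta=1/(2\kappa')$, so that $N^{\kappa'}\le g_R^{-1/2}$. Cauchy's estimate gives
\[
\Big|S-\sum_{k<n'}S_k^\Lambda g_R^k\Big|\le Cg_R^{n'}N^{\kappa'(n'+d)}\le Cg_R^n .
\]
The $S_k^\Lambda$ are bounded and lie within $C\Lambda^{-1/2}$ of the $S_k$. This proves (\ref{final}).
\end{proof}

\section{Energy Levels}

Theorem~\ref{main} concerns Euclidean correlation functions with fixed test functions. Case (a) includes vacuum polarization and the scattering of light by light, and case (b) includes the electron self-energy and the vertex, each to all orders. The parameters $1$ and $g_R$ are the mass and charge of the scheme fixed above, not the on-shell values.

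An energy level, such as the one computed in \cite{HS}, is the rate of decay of a correlation function as the time tends to infinity, in the presence of a nucleus. We have not proved that this limit can be interchanged with the expansion, so a derivation of the Lamb shift from the relativistic theory needs a further argument.

Our estimates also lose powers of $\log\Lambda$. They therefore stop short of the Landau scale $\Lambda\sim\exp(c/\alpha)$, at which the expansion is expected to break down.

\end{document}
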